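\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\UN}{\mathrm{U}(N)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\iii}[1]{|\!|\!|#1|\!|\!|}
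\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large Random matrix statistics for the edge states\\[3pt] of the magnetic Laplacian with a random potential}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{Abstract:} We consider the Dirichlet magnetic Laplacian with field $\eps^{-2}$ in a smooth planar domain, perturbed by a random potential of alloy type whose size is comparable to the Landau gaps. Equivalently, we restrict one fixed random Landau Hamiltonian to a growing domain. Under an explicit condition on the energy, we prove that the local eigenvalue statistics in the $N$-th Landau gap converge to those of the circular unitary ensemble of size $N$. The same holds for the histogram of the level spacings of a single sample. If the potential is smaller than half the distance between Landau levels, the condition holds at the centre of every sufficiently high gap. Letting $N\to\infty$, we then obtain the sine process and the Gaudin--Mehta law at fixed disorder. We also prove quantum unique ergodicity: outside an event of exponentially small probability, the mass of every edge state is given by a deterministic measure. Bernoulli potentials are allowed.

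\tableofcontents

\section{Introduction}

This paper deals with the eigenvalues and eigenfunctions of the random Schr\"odinger operator
\begin{equation}\label{H}
H_\eps:=-(\nabla-i\eps^{-2}a)^2+\eps^{-2}V_\omega(\cdot/\eps),\qquad \nabla\times a=1,
\end{equation}
with Dirichlet boundary conditions in a bounded, simply connected domain $\Omega\subset\R^2$. The potential $V_\omega$ is a sum of impurities with independent strengths, and it does not depend on $\eps$. A dilation turns $\eps^2H_\eps$ into the restriction of $-(\nabla-ia)^2+V_\omega$ to $\eps^{-1}\Omega$. The strong field limit $\eps\downarrow0$ is therefore also the infinite volume limit at fixed disorder.

\bigskip

The eigenvalues of $\eps^2H_\eps$ that lie well inside the $N$-th Landau gap $(2N-1,2N+1)$ belong to \emph{edge states}, which live at distance $\eps$ from $\partial\Omega$. For $V_\omega=0$ these were described by Giunti and Vel\'azquez \cite{GV}; see also \cite{FLRV}. There are $N$ channels along the boundary, which do not interact. Each has its own velocity and produces its own ladder of eigenvalues. The mass of an eigenfunction is spread evenly along $\partial\Omega$, but its division among the channels varies from one eigenfunction to the next. The analysis of \cite{GV} allows for potentials of size $\eps^{-1}$. The potential in \eqref{H} has size $\eps^{-2}$, and it scatters the channels into each other about $\eps^{-1}$ times during one turn around the sample.

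\bigskip

Our results (Theorems \ref{t.stat} and \ref{t.que}, Corollary \ref{c.sine}) describe what this scattering does, at the energies which satisfy the explicit condition \eqref{admissible}.
\begin{itemize}
\item The $N$ ladders acquire a common step. Their relative positions are distributed like the eigenvalues of a Haar distributed matrix in $\UN$. The level statistics thus depend only on $N$, the Hall conductance of the gap, and not on the domain or on the law of the impurities.
\item For one fixed random potential, the statistics in high gaps converge to those of the Gaussian unitary ensemble.
\item All edge states with nearly the same energy have the same, deterministic, distribution of mass, both along the boundary and across it.
\end{itemize}

\bigskip

That edge states survive disorder was predicted by Halperin \cite{Halperin}. For infinite boundaries, continuous or absolutely continuous spectrum was obtained from the positivity of the edge current in \cite{MMP,DBP,FGW}. Absolutely continuous spectrum was later derived from topological indices \cite{BW,DSZ}, recently also in a mobility gap \cite{BY}. These results do not concern the individual levels of a finite sample. The work closest to ours is that of Macris \cite{Macris}. He proved that on a half-cylinder of circumference $L$, in the first gap and for weak disorder, consecutive edge levels are at least $c/L$ apart, so that their statistics cannot be those of a Gaussian ensemble. We identify the limiting statistics in every gap. They are those of an arithmetic progression for $N=1$, and they do approach a Gaussian ensemble as $N$ grows.

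\bigskip

It is a general conjecture that localized states of random Schr\"odinger operators have Poisson statistics, while extended states have random matrix statistics. The first half goes back to Molchanov and Minami \cite{Molchanov,Minami}. Random matrix statistics have been obtained when the disorder decays in space or vanishes as the volume grows \cite{KS,KVV,VV,SV}, and for band matrices whose band width diverges \cite{YY}. In one dimension, absolutely continuous spectrum leads to equally spaced levels \cite{ALS}. We are not aware of an earlier derivation of the circular ensembles, or of the sine process, for a Schr\"odinger operator in Euclidean space with a stationary random potential of fixed strength. Our theorems concern the edge spectrum, and they say nothing about the conjecture in the bulk.

\bigskip

As for the techniques, the starting point is the positive commutator of \cite{DBP,FGW}, which we combine with exponential weights in the manner of Combes and Thomas \cite{CT}. The picture of disorder as a random unitary rotation of co-propagating channels is familiar in physics, where it is built into effective models \cite{KF,CD}. Here we derive it from the Schr\"odinger equation and prove that the rotations generate all of $\UN$. We then adapt the argument of Kawada and It\^o \cite{KI} for random walks on compact groups.

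\section{Setting and main results}

\subsection{The magnetic Laplacian in the half-plane}\label{s.flat}

In the half-plane $\{(s,t):t>0\}$ let
\[
H_0:=-\partial_t^2+\Pi^2,\qquad \Pi:=-i\partial_s+t,
\]
with Dirichlet conditions. The Fourier transform in $s$ reduces $H_0$ to the Dirichlet oscillators $\mathcal O(k)=-\partial_t^2+(t+k)^2$ on $\R_+$. Their eigenvalues $\nu_0(k)<\nu_1(k)<\cdots$ are analytic, satisfy $\nu_n'>0$, and increase from $2n+1$ to $+\infty$ as $k$ runs through $\R$ (see \cite{DBP}).

For $E\in(2N-1,2N+1)$, $N\geq1$, there are thus exactly $N$ wave numbers $k_1(E)<\dots<k_N(E)$ for which $E$ is an eigenvalue of $\mathcal O(k)$. Each is strictly increasing in $E$. We denote by $\phi_l(s,t)=e^{ik_ls}\phi_l(0,t)$ the corresponding solutions of $H_0\phi=E\phi$. By the Feynman--Hellmann formula and $\nu_n'>0$, we may normalize them by $2\int(t+k_l)|\phi_l|^2\,\d t=1$. They are parabolic cylinder functions of $t$, so that \cite[\S12.9]{DLMF}
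\begin{equation}\label{tail}
\phi_l(0,t)=c_l\,t^{(E-1)/2}e^{-(t+k_l)^2/2}(1+o(1))\quad\text{as }t\to\infty,\qquad c_l\neq0.
\end{equation}

\subsection{Main results}

We assume that $\partial\Omega$ is of class $C^4$ and has length $1$, and we parametrize it counterclockwise by arc length, $f:\R/\Z\to\partial\Omega$. The potential is
\[
V_\omega(y)=\sum_{j\in\Z^2}\omega_j\,u(y-j),
\]
where
\begin{itemize}
\item[(A1)] $u\in C^1_c(\R^2)$ is radial, non-negative and not identically zero;
\item[(A2)] the $\omega_j\in[-1,1]$ are independent and identically distributed, and the support of their law contains $0$ and at least one other point.
\end{itemize}
We put $v_0:=\sup_y\sum_ju(y-j)$, $v_1:=\sup_y\sum_j|\nabla u(y-j)|$ and $r_0:=\max\{|z|:z\in\supp u\}$. With $h_n$ the normalized Hermite functions, let
\[
D(E):=\min_{n\geq0}|2n+1-E|,\qquad \Lambda(E):=\sup_{k\in\R}\sum_{n\geq0}\frac{h_n(k)^2}{(2n+1-E)^2}.
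\]
We call $E\in(2N-1,2N+1)$ \emph{admissible} if
\begin{equation}\label{admissible}
\frac{v_0}{D(E)}+\sqrt{v_1\Lambda(E)}<1.
\end{equation}
This is an open condition on $E$, and it does not involve $\eps$ or $\Omega$. It holds for weak disorder, and for slowly varying disorder of any amplitude $v_0<D(E)$. Since $h_n^2\leq\pi^{-1/2}$ \cite[\S18.14]{DLMF}, we have $\Lambda(2N)\leq\pi^{3/2}/4$, so the centres of all gaps are admissible if $v_0+\frac65\sqrt{v_1}<1$. In high gaps the restriction on $v_1$ disappears (Corollary \ref{c.sine}).

From now on, $I$ is a non-degenerate compact interval of admissible energies in the $N$-th gap. We write $E_1\leq E_2\leq\cdots$ for the eigenvalues of $\eps^2H_\eps$, and $\Psi_j$ for any choice of normalized eigenfunctions.

\medskip

If $U\in\UN$ has eigenvalues $e^{i\theta_1},\dots,e^{i\theta_N}$, we consider the $N$-periodic configuration of density one
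\[
\Xi(U):=\sum_{l=1}^N\sum_{m\in\Z}\delta_{N(m+\theta_l/2\pi)}.
\]
We denote it by $\Xi_N$ when $U$ is Haar distributed. We denote by $p_N$ the law of a gap chosen uniformly among the $N$ gaps in one period of $\Xi_N$. For instance, $p_1=\delta_1$, and $p_2$ has density $\sin^2(\pi x/2)$ on $[0,2]$. Point processes are endowed with the vague topology.

\begin{thm}\label{t.stat}
There are deterministic functions $\rho_\eps:I\to\R$, with $C^{-1}\leq\eps\rho_\eps\leq C$, such that the following holds as $\eps\downarrow0$.
\begin{itemize}
\item[(a)] For any distinct $\lambda_1,\dots,\lambda_r\in I$, the point processes
\[
\sum_j\delta_{\rho_\eps(\lambda_i)(E_j-\lambda_i)},\qquad i=1,\dots,r,
\]
converge jointly in law to $r$ independent copies of $\Xi_N$.
\item[(b)] The empirical distribution of the spacings converges weakly, in probability:
\[
\frac1{\#\{j:E_j\in I\}}\sum_{E_j\in I}\delta_{\rho_\eps(E_j)(E_{j+1}-E_j)}\longrightarrow p_N.
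\]
\item[(c)] For every $\delta>0$ there is $c>0$ such that, for small $\eps$,
\[
\PP\Bigl(\max_{E_j\in I}\bigl|\rho_\eps(E_j)(E_{j+N}-E_j)-N\bigr|>\delta\Bigr)\leq e^{-c/\eps}.
\]
\end{itemize}
\end{thm}

\begin{cor}\label{c.sine}
Fix any potential satisfying (A1), (A2) and $v_0<1$. Then $2N$ is admissible for all large $N$. If first $\eps\downarrow0$ and then $N\to\infty$, the process in (a) at $\lambda=2N$ converges to the determinantal process with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$. In the same limit, the distribution in (b) converges to the Gaudin--Mehta law of the Gaussian unitary ensemble.
\end{cor}

The next theorem concerns the eigenfunctions. The observable $F$ is allowed to depend on $\eps$. It may, for example, resolve the profile of $\Psi_j$ at distance $\eps$ from the boundary.

\begin{thm}\label{t.que}
There are deterministic probability measures $\mu_{\eps,E}$ on $\Omega$, $E\in I$, with the following property. For every $\delta>0$ there are $c,\eps_0>0$ such that, for all $\eps<\eps_0$ and all Borel functions $F:\Omega\to[-1,1]$,
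\begin{equation}\label{que}
\PP\Bigl(\max_{E_j\in I}\Bigl|\int_\Omega F|\Psi_j|^2-\int_\Omega F\,\d\mu_{\eps,E_j}\Bigr|>\delta\Bigr)\leq e^{-c/\eps}.
\end{equation}
Suppose also that the curvature of $\partial\Omega$ vanishes only on a set of length zero. Then there is a continuous function $\varrho:I\times\mathbb S^1\to(0,\infty)$, independent of $\Omega$, such that for $F\in C(\overline\Omega)$, uniformly in $E\in I$,
\begin{equation}\label{limit}
\eps\rho_\eps(E)\int_\Omega F\,\d\mu_{\eps,E}\longrightarrow\int_0^1F(f(\xi))\,\varrho(E,f'(\xi))\,\d\xi.
\end{equation}
\end{thm}

\subsection{Main ideas in the proofs of Theorems \ref{t.stat} and \ref{t.que}}

We unroll a collar of the boundary onto a half-plane. For every realization of the disorder, the bounded solutions at energy $E$ form a space of dimension $N$, on which the current along the boundary is a scalar product. One turn around $\partial\Omega$ acts on this space as a unitary map $U(E)$. The eigenvalues are the energies at which an eigenphase of $U(E)$ crosses $2\pi\Z$. The speed of an eigenphase is the mass of the corresponding solution of unit current.

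Two facts then have to be shown. The first is that $U(E)$ is asymptotically Haar distributed. The second is that the mass, as a Hermitian form on the space of solutions, is asymptotically a deterministic multiple of the current. The second fact says both that all eigenphases move at the same speed and that all eigenfunctions look alike.

Both facts come from the mixing of the channels. The map $U(E)$ is not a product of independent matrices, because the solutions depend on the whole potential. We therefore look for stretches of the boundary which are almost free of impurities except at a few marked sites, and we condition on everything else. Up to a small error, each stretch contributes an independent scattering matrix of the clean half-plane.

It remains to see that these matrices generate $\UN$, whatever the shape and the law of the impurities. For this we use impurities far from the boundary. Their effect is tiny, but it can be computed from \eqref{tail}. It is asymptotically of rank one, and it acts on the different channels at different exponential scales.

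\subsection{Scope of the results}

Condition \eqref{admissible} is used only in Lemma \ref{l.coercive}. We do not treat energies in a spectral gap of the bulk operator which violate it, nor energies in a mobility gap. The mixing argument is qualitative, so it does not say how fast $N$ may grow with $\eps^{-1}$ in Corollary \ref{c.sine}.

\subsection{Notation}

We fix a compact interval $I'$ of admissible energies which contains $I$ in its interior. Constants $c$, $C$, and those implied by $\lesssim$, may depend on $\Omega$, $u$, $I'$ and the law of $\omega_0$. They do not depend on $\eps$, $\omega$ or $E\in I'$. Scalar products are linear in the second argument. We write $O(\eps^\infty)$ for a quantity which is $O(\eps^n)$ for every $n$.

On the half-plane we set $e(\psi):=|\psi|^2+|\partial_t\psi|^2+|\Pi\psi|^2$. The space $\cH^1$ is the completion of $C_c^\infty(\R\times(0,\infty))$ for the norm $\|\psi\|_+^2=\int e(\psi)$. Its dual is $\cH^{-1}$, with norm $\|\cdot\|_-$. For $x\in\R$ we put $\Sigma_x:=[x,x+1)\times\R_+$ and $\eta_x(s):=\min\{1,(s-x)_+\}$.

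\section{Proof of Theorems \ref{t.stat} and \ref{t.que} and of Corollary \ref{c.sine}}

\subsection{The Hamiltonian $H_\eps$ in curvilinear coordinates}

Let $L:=\eps^{-1}$ and $\gamma(s):=Lf(\eps s)$. Let $n(s)$ be the inner normal and $\kappa(s)=O(\eps)$ the curvature of $\gamma$. In a collar of $\partial(L\Omega)$ we use the coordinates $y(s,t)=\gamma(s)+tn(s)$, and the gauge in which the magnetic potential is $(L|\Omega|-t+\kappa t^2/2)\,\d s$. We multiply wave functions by $(1-t\kappa)^{1/2}e^{-iL|\Omega|s}$. The quadratic form of $\eps^2H_\eps$ in the collar then becomes
\begin{equation}\label{form}
h(\psi,\psi)=\int|\partial_t\psi|^2+g\,|(\Pi+\beta)\psi|^2+(V+w)|\psi|^2,
\end{equation}
with $g=(1-t\kappa)^{-2}$, $\beta=-\kappa t^2/2$, $V=V_\omega\circ y$, and a geometric potential $w=O(\eps^2)$. The wave functions satisfy
\begin{equation}\label{monodromy}
U\psi=\psi,\qquad\text{where}\quad (U\psi)(s,t):=e^{iL^2|\Omega|}\psi(s+L,t).
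\end{equation}

Let $t_*:=\eps^{-1/4}$. We keep $g,\beta,w$ for $t<t_*$, and we set $g=1$, $\beta=w=0$ for $t\geq t_*$. In $V$ we keep only the sites within distance $t_*+r_0$ of $\partial(L\Omega)$. The form \eqref{form} now defines an $L$-periodic operator $\hat H$ on the whole half-plane. We denote by $\hat H_{\rm cyl}$ its realization on the period $[0,L)\times\R_+$ with the condition \eqref{monodromy}.

\begin{lem}\label{l.reduction}
In a fixed neighbourhood of $I$, the spectrum of $\hat H_{\rm cyl}$ is discrete and agrees with that of $\eps^2H_\eps$, counted with multiplicity, up to errors $O(\eps^\infty)$. If $E_j\in I$, the mass of $\Psi_j$ outside $\{t<t_*/2\}$ is $O(\eps^\infty)$. Cutting off $\Psi_j$ between $t_*/2$ and $t_*$ gives a function $\psi$ with $U\psi=\psi$ and $(\hat H-E_j)\psi=O(\eps^\infty)$ in $L^2$ of one period.
\end{lem}

This lemma and the next two are deterministic, and are proved in Section \ref{s.aux}.

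\subsection{Edge modes and their monodromy}

Let $\cC$ be the class of Dirichlet operators in the half-plane defined by forms \eqref{form} with real measurable coefficients such that
\[
|V|\leq v_0,\qquad|\partial_tV|\leq v_1,\qquad|g-1|+|\beta|+|w|\leq\delta_0.
\]
The small constant $\delta_0>0$, and the constant $\alpha>0$ below, are fixed in Section \ref{s.aux}. The set of coefficients is convex and invariant under translations in $s$. For $\hat H$ we have $|g-1|+|\beta|+|w|\lesssim\eps^{1/2}$, so $\hat H\in\cC$ for all $\omega$ if $\eps$ is small.

Let $\iii{\psi}_x:=\|e^{-\alpha|s-x|}\psi\|_+$. These norms all define the same space $X=e^{\alpha|s|}\cH^1$. For $H\in\cC$ we define the space of \emph{modes} and the \emph{current} through $\Sigma_x$ by
\[
\cM(H,E):=\{\psi\in X:(H-E)\psi=0\},\qquad
\cJ_x(\phi,\psi):=\int_{\Sigma_x}g\Bigl(\bar\phi\,(\Pi+\beta)\psi+\overline{(\Pi+\beta)\phi}\,\psi\Bigr).
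\]
For $\eta=\eta_x-\eta_y$, the Leibniz rule gives $\cJ_x(\phi,\psi)-\cJ_y(\phi,\psi)=i\bigl(h(\phi,\eta\psi)-h(\eta\phi,\psi)\bigr)$. Hence, if $H,H'\in\cC$ differ only in their potentials $V,V'$, then for $\phi\in\cM(H',E')$ and $\psi\in\cM(H,E)$
\begin{equation}\label{green}
\cJ_x(\phi,\psi)-\cJ_y(\phi,\psi)=i\int(\eta_x-\eta_y)(E'-E+V-V')\,\bar\phi\,\psi.
\end{equation}
In particular, the restriction $\cJ$ of $\cJ_x$ to $\cM(H,E)$ does not depend on $x$.

\begin{lem}\label{l.modes}
Let $H\in\cC$ and $E\in I'$. Then $\cM(H,E)$ has dimension $N$, and $\cJ$ is a scalar product on it. If $\cJ(\psi,\psi)=1$, then for all $x\in\R$
\begin{equation}\label{bounds}
C^{-1}\leq\int_{\Sigma_x}|\psi|^2\leq\int_{\Sigma_x}e^{2\alpha t}e(\psi)\leq C.
\end{equation}
Locally in $E$, there are orthonormal bases of $\cM(H,E)$ which are real-analytic in $E$ with values in $X$. The functions $\phi_1,\dots,\phi_N$ are an orthonormal basis of $\cM(H_0,E)$.
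\end{lem}

Spaces of modes always carry the scalar product $\cJ$. We measure the distance between two operators near $x$ by
\[
d_x(H,H'):=\bigl\|e^{-\alpha(|s-x|+t)/2}\bigl(|g-g'|+|\beta-\beta'|+|w-w'|+|V-V'|\bigr)\bigr\|_{L^\infty}.
\]

\begin{lem}\label{l.compare}
For $H,H'\in\cC$, $E,E'\in I'$ and $x\in\R$, there is a unitary map $\iota:\cM(H,E)\to\cM(H',E')$ such that $\iii{\iota\psi-\psi}_x\lesssim d_x(H,H')+|E-E'|$ for all unit vectors $\psi$.
\end{lem}

For a bounded real function $F(s,t)$ which vanishes for large $|s|$, we define a Hermitian operator $q_E(F)$ on $\cM(H,E)$ by $\cJ(\phi,q_E(F)\psi)=\int F\bar\phi\psi$. Let $q'$ be the same object for $H'$. If $|F|\leq1$ and $F=0$ for $|s-x|>\ell$, Lemmas \ref{l.modes} and \ref{l.compare} give
\begin{equation}\label{q.compare}
\|\iota^{-1}q'_{E'}(F)\iota-q_E(F)\|\leq C_\ell\bigl(d_x(H,H')+|E-E'|\bigr).
\end{equation}

Unless stated otherwise, we now take $H=\hat H$. By periodicity and conservation of the current, the map $U$ in \eqref{monodromy} restricts to a unitary operator $U(E)$ on $\cM(\hat H,E)$. We define
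\[
Q(E):=q_E(\mathbf 1_{\{0\leq s<L\}}),\qquad \rho_\eps(E):=\frac1{2\pi}\,\E\tr Q(E).
\]
Applying \eqref{bounds} and \eqref{q.compare} to each strip $\Sigma_n$, we obtain
\begin{equation}\label{rho}
C^{-1}L\leq Q(E)\leq CL,\qquad C^{-1}L\leq\rho_\eps(E)\leq CL,\qquad|\rho_\eps(E)-\rho_\eps(E')|\lesssim L|E-E'|.
\end{equation}

\begin{lem}\label{l.phases}
The eigenvalues of $U(E)$ can be written as $e^{i\theta_1(E)},\dots,e^{i\theta_N(E)}$, with $\theta_l$ real-analytic on $I'$. Each $\theta_l'(E)$ lies between the smallest and the largest eigenvalue of $Q(E)$. The multiplicity of $E$ as an eigenvalue of $\hat H_{\rm cyl}$ is $\#\{l:\theta_l(E)\in2\pi\Z\}$.
\end{lem}

\begin{proof}
The eigenfunctions of $\hat H_{\rm cyl}$ are the modes fixed by $U$, which gives the last statement. In an analytic orthonormal basis, $U(E)$ is a real-analytic unitary matrix. By Rellich's theorem \cite[Section II.6]{Kato}, it has analytic eigenphases $\theta(E)$ and analytic unit eigenvectors $\psi_E$. Identity \eqref{green} with $x=0$ and $y=L$ reads
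\[
\bigl(1-e^{i(\theta(E)-\theta(E'))}\bigr)\cJ_0(\psi_{E'},\psi_E)=i(E'-E)\int(\eta_0-\eta_L)\,\overline{\psi_{E'}}\,\psi_E.
\]
We divide by $E'-E$ and let $E'\to E$. Since $|\psi_E|$ is $L$-periodic, we get $\theta'(E)=\cJ(\psi_E,Q(E)\psi_E)$.
\end{proof}

\subsection{Proof of the main results}

The probabilistic input consists of the next two propositions, which are proved in Section \ref{s.mixing}.

\begin{prop}\label{p.haar}
Let $\lambda_1<\dots<\lambda_r$ belong to $I'$. As $\eps\downarrow0$, the conjugacy classes of $U(\lambda_1),\dots,U(\lambda_r)$ converge jointly in law to those of $r$ independent Haar distributed elements of $\UN$.
\end{prop}

\begin{prop}\label{p.scalar}
For every $\delta>0$ there are $c,\eps_0>0$ such that, for $\eps<\eps_0$ and every deterministic $F$ with $|F|\leq\mathbf 1_{\{0\leq s<L\}}$,
\[
\PP\Bigl(\sup_{E\in I'}\Bigl\|q_E(F)-\frac{\E\tr q_E(F)}N\,\mathrm{Id}\Bigr\|>\delta L\Bigr)\leq e^{-cL}.
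\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t.stat}]
By Lemma \ref{l.reduction}, we may work with the eigenvalues of $\hat H_{\rm cyl}$. Let $\delta$ be small. By Proposition \ref{p.scalar} and Lemma \ref{l.phases}, outside an event of probability $e^{-cL}$ we have $|\theta_l'-2\pi\rho_\eps/N|\leq\delta L$ on $I'$ for all $l$. Fix $A\geq1$. By \eqref{rho}, for all $\lambda\in I$ and $|E-\lambda|\leq A\eps$ we then have
\[
\frac N{2\pi}\bigl(\theta_l(E)-\theta_l(\lambda)\bigr)=\rho_\eps(\lambda)(E-\lambda)\bigl(1+O(\delta+A\eps)\bigr).
\]
The eigenvalues are the solutions of $\theta_l(E)\in2\pi\Z$. We have thus shown the following.
\begin{itemize}
\item[$(*)$] Simultaneously for all $\lambda\in I$, and in any fixed bounded window, the rescaled eigenvalues $\rho_\eps(\lambda)(E_j-\lambda)$ are obtained from the points of $\Xi(U(\lambda)^{-1})$ by displacements $O(\delta+\eps)$.
\end{itemize}
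The matching in $(*)$ may be taken to preserve the order. Since $\Xi(U)$ is $N$-periodic with $N$ points per period, $(*)$ with $\lambda=E_j$ gives (c). The map $\Xi$ is continuous and the Haar measure is invariant under inversion, so $(*)$ and Proposition \ref{p.haar} give (a).

For (b), let $G$ be bounded and uniformly continuous. Let $\hat G(U)$ be the average of $G$ over the $N$ gaps in one period of $\Xi(U^{-1})$. This is a continuous class function, and its Haar average is $\bar G:=\int G\,\d p_N$. We divide the eigenvalues in $I$ into consecutive groups of $N$. Consider the group which starts at $E_j$. By $(*)$, the average of $G$ over its $N$ rescaled spacings is close to $\hat G(U(\lambda))$ for every $\lambda\in[E_j,E_{j+N}]$, and $\int_{E_j}^{E_{j+N}}\rho_\eps$ is close to $N$. Summing over the groups, and recalling that $\delta$ is arbitrary, we find
\[
\eps\sum_{E_j\in I}G\bigl(\rho_\eps(E_j)(E_{j+1}-E_j)\bigr)-\int_I\hat G(U(\lambda))\,\eps\rho_\eps(\lambda)\,\d\lambda\longrightarrow0\qquad\text{in probability.}
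\]
By Proposition \ref{p.haar} with $r=2$, we have $\E[(\hat G(U(\lambda))-\bar G)(\hat G(U(\lambda'))-\bar G)]\to0$ for $\lambda\neq\lambda'$. By dominated convergence, $\int_I(\hat G(U(\lambda))-\bar G)\,\eps\rho_\eps\,\d\lambda\to0$ in $L^2(\PP)$. Dividing by the result for $G=1$ gives (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.sine}]
We have $\|h_n\|_\infty=O(n^{-1/12})$ \cite[Section 8.91]{Szego}. Hence $\Lambda(2N)\leq\sum_n\|h_n\|_\infty^2(2n+1-2N)^{-2}\to0$. Since $D(2N)=1$, condition \eqref{admissible} holds for large $N$. On an interval of length $N$, the process $\Xi_N$ is determinantal with kernel $\frac{\sin\pi(x-y)}{N\sin(\pi(x-y)/N)}$. Its convergence to the sine process, and that of $p_N$ to the Gaudin--Mehta law, are classical \cite{KatzSarnak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.que}]
\emph{Step 1. Proof of \eqref{que}.} For $F:\Omega\to[-1,1]$, let $\tilde F(s,t):=F(\eps y(s,t))$ on $[0,L)\times(0,t_*)$, and $\tilde F:=0$ elsewhere. The map $F\mapsto\E\tr q_E(\tilde F)$ is a positive measure on $\Omega$. By \eqref{bounds}, its mass is $2\pi\rho_\eps(E)+O(\eps^\infty)$. We define $\mu_{\eps,E}$ by normalizing it.

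Let $\psi$ be obtained from $\Psi_j$ as in Lemma \ref{l.reduction}. By \eqref{stability} in Lemma \ref{l.inverse}, for each $n\in\Z$ there is $\psi_n\in\cM(\hat H,E_j)$ with $\iii{\psi-\psi_n}_n=O(\eps^\infty)$. By the lower bound in \eqref{bounds}, the mode $\psi_{n+1}-\psi_n$ has norm $O(\eps^\infty)$. Summing at most $L+1$ such differences, we get $\psi=\psi_0+O(\eps^\infty)$ in $L^2$ of the period. Therefore
\[
\int_\Omega F|\Psi_j|^2=\frac{\cJ(\psi_0,q_{E_j}(\tilde F)\psi_0)}{\cJ(\psi_0,Q(E_j)\psi_0)}+O(\eps^\infty).
\]
We apply Proposition \ref{p.scalar} to the numerator and to the denominator. Together with \eqref{rho}, this gives \eqref{que}.

\medskip

\emph{Step 2. Proof of \eqref{limit}.} Let $\mathcal Z$ be the compact family of lattices $R(\Z^2+z)$, with $R\in\mathrm{SO}(2)$ and $z\in[0,1]^2$. For a subset $Y$ of such a lattice, put $V_Y:=\sum_{p\in Y}\omega_pu(\cdot-p)$. Then $H_0+V_Y\in\cC$. For $x\in\R$, let $Z_x\in\mathcal Z$ be the image of $\Z^2$ under the rigid motion which sends $\gamma(x)$ to $0$ and $\gamma'(x)$ to $(1,0)$. The sites keep their variables $\omega$. The curvature of $\gamma$ is $O(\eps)$ and $t_*\to\infty$, so
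\begin{equation}\label{flatten}
\sup_{x,\omega}\ d_x\bigl(\hat H,\ H_0+V_{Z_x}(\cdot-(x,0))\bigr)\longrightarrow0\qquad\text{as }\eps\downarrow0.
\end{equation}
Let $\varrho_0(E,Z):=\frac1{2\pi}\E\tr q_E(\mathbf 1_{\Sigma_0})$, computed for the operator $H_0+V_Z$. By \eqref{bounds} and \eqref{q.compare}, this function is positive, continuous, and Lipschitz in $E$. By \eqref{flatten}, \eqref{q.compare} and the decay in \eqref{bounds}, the left-hand side of \eqref{limit} equals
\[
\int_0^1F(f(\xi))\,\varrho_0(E,Z_{L\xi})\,\d\xi+o(1)=\int_0^1F(f(\xi))\,\frac1\ell\int_0^\ell\varrho_0\bigl(E,Z_{L\xi}-(s,0)\bigr)\,\d s\,\d\xi+o(1)
\]
for each fixed $\ell$. Here we used that $Z_{x+s}$ is $o(1)$-close to $Z_x-(s,0)$ for $0\leq s\leq\ell$.

Let $\varrho(E,v)$ be the average over $z$ of $\varrho_0(E,R(\Z^2+z))$, where $Rv=(1,0)$. If $f'(\xi)$ has irrational slope, then by Weyl's equidistribution theorem the inner average tends to $\varrho(E,f'(\xi))$ as $\ell\to\infty$, uniformly in $z$. Only countably many points of non-zero curvature have a rational or vertical tangent, so this applies to almost every $\xi$. Dominated convergence gives \eqref{limit}. The convergence is uniform in $E$ by the Lipschitz bounds.
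\end{proof}

\section{Proof of Propositions \ref{p.haar} and \ref{p.scalar}}\label{s.mixing}

Let $H,H^\flat\in\cC$ differ only in their potentials $V$. We define $\tau_x=\tau_x(H,H^\flat):\cM(H^\flat,E)\to\cM(H,E)$ by
\begin{equation}\label{tau}
\cJ(\phi,\tau_x\psi)=\cJ_x(\phi,\psi)\qquad\text{for all }\phi\in\cM(H,E).
\end{equation}
By \eqref{green}, we have $\tau_x=\tau_y$ if $x<y$ and the two potentials agree for $x\leq s\leq y+1$.

Let $W$ have compact support, with $H_0+W\in\cC$. We denote by $\tau_-$ and $\tau_+$ the values of $\tau_x(H_0+W,H_0)$ to the left and to the right of $\supp W$. They are unitary by Lemma \ref{l.scattering}. The \emph{scattering matrix} $S_E(W)\in\UN$ is the matrix of $\tau_+^{-1}\tau_-$ in the basis $\phi_1,\dots,\phi_N$. Given $\lambda_1<\dots<\lambda_r$ in $I'$, we write
\[
S(W):=(S_{\lambda_1}(W),\dots,S_{\lambda_r}(W))\in\UN^r.
\]

\begin{lem}\label{l.gap}
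Let $\cR$ be a finite-dimensional unitary representation of $\UN^r$ with no non-zero invariant vector. There are $\ell_1<\infty$ and $\vartheta<1$ such that every $Z\in\mathcal Z$ has a subset $Y(Z)\subset\{|p|\leq\ell_1\}$ with
\[
\|\E\,\cR(S(V_{Y(Z)}))\|\leq\vartheta.
\]
\end{lem}

\begin{proof}
Fix $Z$, and a point $\bar\omega\neq0$ in the support of $\omega_0$. Let $S_p:=S(\bar\omega u(\cdot-p))$. By Lemma \ref{l.dense}, the $S_p$ with $p\in Z$ generate a dense subgroup of $\UN^r$. Hence no non-zero vector is fixed by all $\cR(S_p)$. As the dimension is finite, the same is true when $p$ ranges over a suitable finite set $Y\subset Z$.

Suppose that $|\E\,\cR(S(V_Y))v|=1$ for a unit vector $v$. Then $\cR(S(V_Y))v$ is almost surely constant. By continuity (Lemma \ref{l.scattering}), it is constant on the support of the law of $(\omega_p)_{p\in Y}$. This support contains $0$, where the value is $v$. It also contains the configurations with one entry $\bar\omega$ and all others zero. So $v$ is fixed by $\cR(S_p)$ for all $p\in Y$, a contradiction.

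Thus the norm is less than $1$. It depends continuously on the positions of the points of $Y$, and we conclude by the compactness of $\mathcal Z$.
\end{proof}

We write $\mathring q:=q-\frac{\tr q}N\,\mathrm{Id}$ for the traceless part of $q$.

\begin{lem}\label{l.mixing}
\begin{itemize}
\item[(a)] Let $\chi$ be the character of a non-trivial irreducible representation of $\UN^r$. Then $\E\,\chi(U(\lambda_1),\dots,U(\lambda_r))\to0$ as $\eps\downarrow0$.
\item[(b)] For $E\in I'$ and $\sigma>0$ there are $\ell_0,\eps_0>0$ with the following property. If $\eps<\eps_0$, $\ell_0\leq m-n\leq L/2$, and $F$ is deterministic with $|F|\leq1$, then
\[
\bigl|\E\tr\bigl(\mathring q_E(F\mathbf 1_{\Sigma_n})\,\mathring q_E(F\mathbf 1_{\Sigma_m})\bigr)\bigr|\leq\sigma.
\]
\end{itemize}
\end{lem}

We first deduce the two propositions from this lemma.

\begin{proof}[Proof of Proposition \ref{p.haar}]
By the Peter--Weyl theorem, the irreducible characters span a dense subspace of the continuous class functions on $\UN^r$. The non-trivial ones have Haar average zero. So the claim follows from Lemma \ref{l.mixing}(a).
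\end{proof}

\begin{proof}[Proof of Proposition \ref{p.scalar}]
Fix $E_0\in I'$. For an integer $\ell$, let $F_i$ be the restriction of $F$ to $\{i\ell\leq s<(i+1)\ell\}$. We write $\mathring q_{E_0}(F_i)$ as a sum over $\ell$ strips and apply Lemma \ref{l.mixing}(b) with $\sigma=\delta^2/2$. If $\ell$ is large and then $\eps$ is small, this gives
\[
\E\tr\bigl(\mathring q_{E_0}(F_i)^2\bigr)\leq C\ell_0\ell+\sigma\ell^2\leq\delta^2\ell^2.
\]
Put $A(E):=\sum_i\|\mathring q_E(F_i)\|$ and $B(E):=\sum_i\tr q_E(F_i)$. Then $\E A(E_0)\leq2\delta L$, and the norm in the proposition is at most $A(E)+|B(E)-\E B(E)|$.

Every term of $A$ and $B$ is invariant under unitary conjugation. We may therefore apply \eqref{q.compare} to each term separately, with $x=i\ell$. This shows, first, that $A$ and $B$ are Lipschitz in $E$ with constant $C_\ell L$. Second, let $j$ be a site at distance $t_j$ from $\partial(L\Omega)$, with nearest point $\gamma(s_j)$. Changing $\omega_j$ moves $\hat H$ by at most $Ce^{-\alpha(\dist(x,s_j+L\Z)+t_j)/2}$ in the distance $d_x$. Summing over $i$, we see that $A$ and $B$ change by at most $b_j:=C_\ell e^{-\alpha t_j/2}$. Moreover $\sum_jb_j^2\leq C_\ell L$.

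McDiarmid's inequality \cite{McD} states that a function of independent variables with these bounded differences deviates from its mean by more than $\delta L$ with probability at most $2\exp(-2\delta^2L^2/\sum_jb_j^2)$. We apply it to $A(E_0)$ and $B(E_0)$. Outside an event of probability $4e^{-cL}$, the norm in the proposition is then at most $C\delta L$ for all $E$ with $|E-E_0|<\delta/C_\ell$. This neighbourhood does not depend on $\eps$ or $F$, and finitely many such neighbourhoods cover $I'$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.mixing}]
In case (a), let $\cR$ be the given representation and put $n:=0$. In case (b), let $r=1$ and $\lambda_1=E$, and let $\cR$ be the action of $\UN$ by conjugation on traceless matrices. In both cases $\cR$ has no non-zero invariant vector. Let $\ell_1$, $\vartheta$ and $Y(\cdot)$ be given by Lemma \ref{l.gap}, and set $\ell_2:=\ell_1+r_0+2$. All maps between spaces of modes below are $r$-tuples, with one entry for each energy.

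We fix an integer $K$ and then $\delta\ll1/K$. After that we choose, in this order, $\ell_3$ large and $\delta'$ small, an integer $M$ large, and $\eps$ small.

\medskip

\emph{Step 1. Conditioning.} Consider the points $x=n+3i\ell_3$, $i=1,\dots,M$. For small $\eps$, the discs of radius $\ell_3$ around the points $\gamma(x)$ are disjoint. We call the sites of $\Z^2$ which correspond to $Y(Z_x)$ the \emph{marked sites} of $x$. They lie in the disc around $\gamma(x)$. We say that $x$ is \emph{good} if $|\omega_j|\leq\delta'$ for all unmarked sites in this disc.

These $M$ events are independent. By (A2), their probabilities are bounded below by a positive constant which depends on $\ell_3$ and $\delta'$, but not on $M$ or $\eps$. We choose $M$ so that, with probability at least $1-\delta$, there are at least $K$ good points. On this event, let $x_1<\dots<x_K$ be the first $K$ of them. This selection depends only on unmarked sites.

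We now freeze all variables except those at the marked sites of $x_1,\dots,x_K$, and we denote by $\E'$ the expectation over the latter. Under $\E'$ these variables are still independent and have their original law. Let $H^\flat$ be the $L$-periodic operator obtained from $\hat H$ by setting them equal to zero. It depends only on the frozen variables. Put $W_i:=V_{Y(Z_{x_i})}$.

\medskip

\emph{Step 2. Factorization.} For small $\eps$, the potentials of $\hat H$ and $H^\flat$ differ only where $\dist(s,x_i+L\Z)\leq\ell_2-1$ for some $i$. Hence $\tau_x(\hat H,H^\flat)$ is constant between these regions. We call its successive values $\tau^{(0)},\dots,\tau^{(K)}$, so that
\[
\tau^{(i-1)}=\tau_{x_i-\ell_2},\qquad\tau^{(i)}=\tau_{x_i+\ell_2},\qquad\tau^{(0)}=\tau_n,\qquad\tau^{(K)}=\tau_{n+L}.
\]
Fix $i$, and translate $x_i$ to the origin. Since $x_i$ is good, \eqref{flatten} gives
\[
d_0(H^\flat,H_0)+d_0(\hat H,H_0+W_i)\lesssim\delta'+e^{-\alpha\ell_3/2}+o(1).
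\]
Lemma \ref{l.compare} provides unitary maps
\[
\iota_i:\C^N\simeq\cM(H_0)\to\cM(H^\flat),\qquad\iota_i':\cM(H_0+W_i)\to\cM(\hat H),
\]
and $\iota_i$ depends only on the frozen variables. We choose $\ell_3$, $\delta'$ and $\eps$ so that these maps move unit vectors by at most $\delta$ in the norm $(\int_{|s|\leq\ell_2+1}e(\cdot))^{1/2}$. The definition \eqref{tau} then gives
\[
\tau^{(i-1)}=\iota_i'\,\tau_-\,\iota_i^{-1}+O(\delta),\qquad\tau^{(i)}=\iota_i'\,\tau_+\,\iota_i^{-1}+O(\delta),
\]
where $\tau_\pm$ belong to the potential $W_i$. So each $\tau^{(i)}$ is within $O(\delta)$ of a unitary map, and $\tau^{(i-1)}=\tau^{(i)}T_i+O(\delta)$ with $T_i:=\iota_iS(W_i)\iota_i^{-1}$. Iterating, we get
\begin{equation}\label{product}
\tau^{(0)}=\tau^{(K)}T+O(K\delta),\qquad T:=T_K\cdots T_1.
\end{equation}
We identify $\cM(H^\flat)$ with $\C^N$ by a fixed orthonormal basis. Under $\E'$ the $T_i$ are independent, and each is conjugate to $S(W_i)$ by a non-random unitary. Lemma \ref{l.gap} thus yields
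\begin{equation}\label{contraction}
\|\E'\,\cR(T)\|\leq\vartheta^K.
\end{equation}

\medskip

\emph{Step 3. Proof of (a).} Let $U^\flat$ be the monodromy of $H^\flat$. By periodicity, $\cJ_{n+L}(\phi,\psi)=\cJ_n(U\phi,U^\flat\psi)$ for $\phi\in\cM(\hat H)$ and $\psi\in\cM(H^\flat)$. This means that $\tau^{(K)}=U^{-1}\tau^{(0)}U^\flat$. With \eqref{product} we obtain
\[
U=\tau^{(0)}\,U^\flat T\,(\tau^{(0)})^{-1}+O(K\delta).
\]
The character $\chi$ is a Lipschitz class function, so $\chi(U)=\tr\bigl(\cR(U^\flat)\cR(T)\bigr)+O(K\delta)$. By \eqref{contraction},
\[
\limsup_{\eps\downarrow0}|\E\chi(U)|\leq C_{\cR}\,(\vartheta^K+K\delta).
\]
We let $\delta\to0$ and then $K\to\infty$.

\medskip

\emph{Step 4. Proof of (b).} Let $\ell_0:=3(M+1)\ell_3$. Then $\tau_m=\tau^{(K)}$. Both $n$ and $m$ are at distance at least $\ell_3$ from the regions where the two potentials differ. For $x\in\{n,m\}$ we may therefore assume that $d_x(\hat H,H^\flat)\leq\delta$. By \eqref{tau}, the unitary map of Lemma \ref{l.compare} at $x$ is then $\tau_x+O(\delta)$.

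Write $q_x$ and $q_x^\flat$ for $q_E(F\mathbf 1_{\Sigma_x})$, computed for $\hat H$ and for $H^\flat$. By \eqref{q.compare}, $q_x=\tau_xq_x^\flat\tau_x^{-1}+O(\delta)$. With \eqref{product} this gives
\[
\tr(\mathring q_n\mathring q_m)=\tr\bigl(T\mathring q_n^\flat T^{-1}\,\mathring q_m^\flat\bigr)+O(K\delta).
\]
The operators $q^\flat_x$ are frozen, and bounded by \eqref{bounds}. By \eqref{contraction}, $|\E\tr(\mathring q_n\mathring q_m)|\leq C(\vartheta^K+K\delta)$. This is at most $\sigma$ for suitable $K$ and $\delta$. None of the choices depends on $n$, $m$ or $F$.
\end{proof}

\section{Auxiliary Lemmas}\label{s.aux}

\subsection{Auxiliary results on operators in the half-plane}

For $H\in\cC$ and $\psi\in\cH^1$, let $J(\psi):=\int_\R\cJ_x(\psi,\psi)\,\d x=2\operatorname{Re}\int g\,\bar\psi\,(\Pi+\beta)\psi$ be the total current.

\begin{lem}\label{l.coercive}
If $\delta_0$ is small enough, then for all $H\in\cC$, $E\in I'$ and $\psi\in\cH^1$
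\begin{align}
c\|\psi\|_+^2&\leq J(\psi)+C\|(H-E)\psi\|_-^2,\label{mourre}\\
\|\psi\|_+&\leq C\|(H-E)\psi\|_-\qquad\text{if $\psi=0$ for $t\leq1$.}\label{bulk}
\end{align}
\end{lem}

\begin{lem}\label{l.inverse}
If $\alpha>0$ is small enough, then $H-E:e^{\pm\alpha s}\cH^1\to e^{\pm\alpha s}\cH^{-1}$ has an inverse $G_\pm$, which is bounded uniformly in $H\in\cC$ and $E\in I'$. The operator $P_x:=(G_+-G_-)[H,\eta_x]$ is a bounded projection of $X$ onto $\cM(H,E)$, and
\begin{equation}\label{stability}
\iii{\psi-P_x\psi}_x\lesssim\|e^{-\alpha|s-x|}(H-E)\psi\|_-\qquad\text{for }\psi\in X.
\end{equation}
\end{lem}

\subsection{Some results on scattering by impurities}

\begin{lem}\label{l.scattering}
Let $W$ have compact support, with $H_0+W\in\cC$. Then $\tau_\pm$ are unitary. If $G_+$ denotes the inverse of Lemma \ref{l.inverse} for $H_0+W$, then
\begin{equation}\label{born}
S_E(W)_{lm}=\delta_{lm}-i\langle\phi_l,W\phi_m\rangle+i\langle W\phi_l,G_+W\phi_m\rangle.
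\end{equation}
In particular, $S_E(W)$ is continuous for uniform convergence of $W$ with supports in a fixed compact set.
\end{lem}

\begin{lem}\label{l.dense}
Let $\lambda_1<\dots<\lambda_r$ belong to $I'$, and let $0<|\bar\omega|\leq1$. Let $p=(s_p,t_p)$ run through a sequence with $t_p\to+\infty$. Then the elements $S_p=S(\bar\omega u(\cdot-p))$ generate a dense subgroup of $\UN^r$.
\end{lem}

\subsection{Proofs}

\begin{proof}[Proof of Lemma \ref{l.coercive}]
Replacing $(g,\beta,w)$ by $(1,0,0)$ changes $H$ and $J$ by $O(\delta_0)$ as forms on $\cH^1$. Both estimates are stable under such a change, so we may assume that $H=H_0+V$.

Suppose first that $\varphi:=(H-E)\psi\in L^2$. For a function $v$ in the domain of $\mathcal O(k)$, integration by parts gives $2\operatorname{Re}\langle v',\mathcal O(k)v\rangle=|v'(0)|^2-2\int(t+k)|v|^2$. We apply this to the partial Fourier transform of $\psi$ and integrate in $k$. It follows that $b:=\|\partial_t\psi(\cdot,0)\|_{L^2(\R)}$ is finite, and that
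\begin{equation}\label{rellich}
J(\psi)=b^2-\int\partial_tV\,|\psi|^2-2\operatorname{Re}\langle\partial_t\psi,\varphi\rangle.
\end{equation}
The extension of $\psi$ by zero satisfies, in the whole plane,
\[
(-\partial_t^2+\Pi^2-E)\psi=\varphi-V\psi-\partial_t\psi(s,0)\,\delta(t).
\]
At frequency $k$, the operator on the left has eigenfunctions $h_n(t+k)$ and eigenvalues $2n+1-E$. The coefficients of $\delta(t)$ in this basis are $h_n(k)$. Therefore
\[
\|\psi\|\leq D(E)^{-1}\bigl(\|\varphi\|+v_0\|\psi\|\bigr)+\Lambda(E)^{1/2}\,b.
\]
By \eqref{admissible} and the compactness of $I'$, this implies $b^2\geq(v_1+c)\|\psi\|^2-C\|\varphi\|^2$. We insert this in \eqref{rellich} and use the energy estimate $\|\psi\|_+\lesssim\|\psi\|+\|\varphi\|$. We obtain $c\|\psi\|_+^2\leq J(\psi)+C\|\varphi\|^2$.

For general $\psi\in\cH^1$, let $\psi_1:=(H-E+i)^{-1}(H-E)\psi$. Then $\|\psi_1\|_+\lesssim\|(H-E)\psi\|_-$, and $(H-E)(\psi-\psi_1)=i\psi_1\in L^2$. The previous estimate for $\psi-\psi_1$ and Young's inequality give \eqref{mourre}.

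For \eqref{bulk}, extend $V$ by zero. The spectrum of $-\partial_t^2+\Pi^2+V$ in the plane is at distance at least $D(E)-v_0>0$ from $E$. So \eqref{bulk} holds with the dual norm of the whole plane on the right-hand side. For distributions supported in $\{t\geq1\}$, this norm is at most $C\|\cdot\|_-$, as one sees by cutting off the test functions.
\end{proof}

We shall use several times that, for a real Lipschitz function $\Phi$ with $|\nabla\Phi|\leq1$,
\begin{equation}\label{conjugation}
\|e^{\Phi}He^{-\Phi}-H\|_{\cH^1\to\cH^{-1}}\lesssim\|\nabla\Phi\|_\infty.
\end{equation}
We fix $\alpha$ so small, in terms of the constants in Lemma \ref{l.coercive} and \eqref{conjugation}, that the terms with a factor $\alpha$ below can be absorbed. Later constants may depend on $\alpha$.

\begin{proof}[Proof of Lemma \ref{l.inverse}]
The operator $e^{\mp\alpha s}He^{\pm\alpha s}$ has the form $h\mp i\alpha J-\alpha^2\int g|\cdot|^2$. Let $\psi\in\cH^1$ and $\varphi:=(e^{\mp\alpha s}He^{\pm\alpha s}-E)\psi$. The imaginary part of $\langle\psi,\varphi\rangle$ gives $\alpha|J(\psi)|\leq\|\psi\|_+\|\varphi\|_-$. By \eqref{mourre} and \eqref{conjugation},
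\[
c\|\psi\|_+^2\leq\alpha^{-1}\|\psi\|_+\|\varphi\|_-+C\|\varphi\|_-^2+C\alpha^2\|\psi\|_+^2.
\]
Hence $\|\psi\|_+\lesssim\|\varphi\|_-$. The operators with the two signs are adjoint to each other, so both are invertible.

For $\psi\in X$, the distribution $[H,\eta_x]\psi\in\cH^{-1}$ is supported in $\overline{\Sigma_x}$. So $P_x$ is bounded on $X$, and its range lies in $\cM(H,E)$. Since $\eta_x\psi\in e^{\alpha s}\cH^1$ and $(1-\eta_x)\psi\in e^{-\alpha s}\cH^1$, we can recover the first function with $G_+$ and the second with $G_-$. This gives
\[
\psi=P_x\psi+G_+\eta_x(H-E)\psi+G_-(1-\eta_x)(H-E)\psi.
\]
Thus $P_x$ is the identity on $\cM(H,E)$, and \eqref{stability} holds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.modes}]
Let $\psi\in\cM(H,E)$ and $\psi_x:=e^{-2\alpha|s-x|}\psi\in\cH^1$. The computation leading to \eqref{green} is valid for any compactly supported Lipschitz function $\eta(s)$. It shows that the current through almost every line $\{s=\text{const}\}$ equals $\cJ(\psi,\psi)$. Hence $J(\psi_x)=\cJ(\psi,\psi)/(2\alpha)$. By \eqref{conjugation}, $\|(H-E)\psi_x\|_-\leq C\alpha\|\psi_x\|_+$. So \eqref{mourre} gives
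\[
\|\psi_x\|_+^2\lesssim\cJ(\psi,\psi)\qquad\text{for all }x\in\R.
\]
In particular, $\cJ$ is positive definite. From now on let $\cJ(\psi,\psi)=1$.

Let $\zeta(t)$ be a smooth function which vanishes for $t\leq1$ and equals $1$ for $t\geq2$. For $A>0$, we apply \eqref{bulk} to $\tilde\psi:=\zeta e^{\alpha\min(t,A)}\psi_x$. By \eqref{conjugation}, and since $\zeta'$ is supported in $[1,2]$, we get $\|\tilde\psi\|_+\leq C\alpha\|\tilde\psi\|_++C\|\psi_x\|_+$. Letting $A\to\infty$ gives the upper bound in \eqref{bounds}. The lower bound follows from it, because
\[
1=\cJ_x(\psi,\psi)\lesssim\Bigl(\int_{\Sigma_x}|\psi|^2\Bigr)^{1/2}\Bigl(\int_{\Sigma_x}e(\psi)\Bigr)^{1/2}.
\]

The projection $P_0$ depends continuously in norm on the coefficients of $H$, and these range over a convex set. Its rank is therefore the same as for $H_0$. For $H_0$ we argue as in the Liouville lemma of \cite{GV}. By \eqref{bounds}, a mode is a tempered distribution in $s$ with values in $L^2(\R_+)$. The operator $\mathcal O(k)-E$ has an inverse which is smooth in $k$ away from $k_1,\dots,k_N$. So the Fourier transform of the mode is supported at these points, and the mode is a sum of the waves $e^{ik_ls}$ multiplied by polynomials in $s$. By \eqref{bounds} the polynomials are constant, so the mode is a combination of the $\phi_l$.

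The $\phi_l$ have unit current. They are orthogonal, because $\cJ$ is invariant under translations and the $k_l$ are distinct. Finally, $P_0$ is analytic in $E$. Applying it to a fixed basis and using the Gram--Schmidt procedure gives local analytic orthonormal bases.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.compare}]
Let $\sigma:=d_x(H,H')+|E-E'|$. By \eqref{bounds}, unit modes are bounded in the norm $\iii{\cdot}_x$. Any unitary map therefore works unless $\sigma$ is small. For a unit vector $\psi\in\cM(H,E)$, estimate \eqref{bounds} gives
\[
\|e^{-\alpha|s-x|}(H'-E')\psi\|_-^2\lesssim\sigma^2\int e^{-\alpha|s-x|+\alpha t}e(\psi)\lesssim\sigma^2.
\]
Let $P$ be the restriction to $\cM(H,E)$ of the projection $P_x$ associated with $(H',E')$. By \eqref{stability}, $\iii{P\psi-\psi}_x\lesssim\sigma$. Computing both currents on $\Sigma_x$, we find $P^*P=\mathrm{Id}+O(\sigma)$. The two spaces have the same dimension, so $\iota:=P(P^*P)^{-1/2}$ has the required properties.
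\end{proof}

\begin{proof}[Proof of Lemma \ref{l.reduction}]
Outside a compact subset of the cylinder, $\hat H_{\rm cyl}$ coincides with $H_0$. Its essential spectrum therefore consists of the Landau levels. By Lemma \ref{l.phases} and \eqref{rho}, it has $O(L)$ eigenvalues in $I'$. By \eqref{bounds}, the normalized eigenfunctions satisfy $\int e^{2\alpha t}e(\psi)\lesssim1$ on a period.

The operator in $L\Omega$ has $O(L^2)$ eigenvalues in $I'$, by the diamagnetic bound on its heat trace. Its eigenfunctions satisfy the same decay estimate, with $t$ the distance to $\partial(L\Omega)$. Indeed, \eqref{bulk} holds for functions supported in $\{t\geq1\}$, with the same proof. We apply it to $\zeta(t)e^{\alpha t}\Psi$ as in the proof of Lemma \ref{l.modes}.

The two operators agree for $t<t_*$. Cutting off the eigenfunctions of either one between $t_*/2$ and $t_*$ thus gives quasimodes of the other. Their errors, and their defects of orthonormality, are $O(e^{-ct_*})$, and there are only polynomially many of them. By the spectral theorem, there is $\sigma=O(\eps^\infty)$ with the following property. If one operator has $m$ eigenvalues in an interval well inside $I'$, then the other has at least $m$ in the $\sigma$-neighbourhood of this interval.

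We split the union of the two spectra into clusters at all gaps longer than $\sigma$. Each cluster has length $O(L^2\sigma)=O(\eps^\infty)$. Away from the endpoints of $I'$, each contains equally many eigenvalues of the two operators.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.scattering}]
For $\phi\in\cM(H_0,E)$, the function $\psi:=\phi-G_+W\phi$ belongs to $\cM(H_0+W,E)$. The difference $\psi-\phi$ lies in $e^{\alpha s}\cH^1$, so it tends to zero on $\Sigma_x$ as $x\to-\infty$. Letting $x\to-\infty$ in \eqref{tau}, we find that $\tau_-\phi=\psi$, and that $\psi$ and $\phi$ carry the same current. Thus $\tau_-$ is unitary. The same argument with $G_-$ applies to $\tau_+$.

Let $\psi_m:=\tau_-\phi_m$. Take $x$ far to the left and $y$ far to the right of $\supp W$. By \eqref{tau},
\[
S_E(W)_{lm}=\cJ(\tau_+\phi_l,\psi_m)=\cJ_y(\phi_l,\psi_m),\qquad\delta_{lm}=\cJ(\tau_-\phi_l,\psi_m)=\cJ_x(\phi_l,\psi_m).
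\]
By \eqref{green}, $S_E(W)_{lm}=\delta_{lm}-i\langle\phi_l,W\psi_m\rangle$. This is \eqref{born}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.dense}]
\emph{Step 1. Asymptotics of $S_p$.} Fix one of the energies, $E=\lambda_i$, and write $u_p:=u(\cdot-p)$. By \eqref{tail}, uniformly for $z=(z_1,z_2)$ with $|z|\leq r_0$,
\[
\phi_l(p+z)=\phi_l(p)\,e^{-t_pz_2}\bigl(b_l(z)+o(1)\bigr),\qquad b_l(z):=e^{ik_lz_1-k_lz_2-z_2^2/2}.
\]
Since $u$ is radial, $z_*:=(0,-r_0)$ is the only point of $\supp u$ at which $z_2$ is minimal. After normalization, the positive measures $u(z)e^{-2t_pz_2}\,\d z$ therefore converge to the point mass at $z_*$. Put
\[
a_l:=\phi_l(p)\,b_l(z_*)\Bigl(\int u(z)e^{-2t_pz_2}\,\d z\Bigr)^{1/2}.
\]
Then $\langle\phi_l,u_p\phi_m\rangle=\bar a_la_m(1+o(1))$.

The functions $u_p\phi_l/a_l$ are bounded in $L^2$, and their $L^2$ norm outside any fixed neighbourhood of $p+z_*$ tends to zero. By H\"older's inequality, they tend to zero in $L^{4/3}$. The diamagnetic and Sobolev inequalities give $\cH^1\subset L^4$, so $\|u_p\phi_l\|_-=o(|a_l|)$. By Lemma \ref{l.inverse}, with the weight centred at $s_p$, the last term of \eqref{born} is $o(|a_la_m|)$. We conclude that
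\begin{equation}\label{rank.one}
S_E(\bar\omega u_p)_{lm}=\delta_{lm}-i\bar\omega\,\bar a_la_m(1+o(1)).
\end{equation}
By \eqref{tail}, all $a_l$ tend to zero, and for any two of the energies
\begin{equation}\label{hierarchy}
a_l(\lambda_i)/a_m(\lambda_j)\to0\qquad\text{whenever }k_l(\lambda_i)>k_m(\lambda_j).
\end{equation}

\medskip

\emph{Step 2. Elements of rank one.} Let $\Gamma$ be the closed subgroup generated by the $S_p$, acting on $(\C^N)^r$, and let $\mathfrak g$ be its Lie algebra. Let $e_1$ be the first basis vector of the first factor. The number $k_1(\lambda_1)$ is strictly smaller than all other $k_l(\lambda_i)$. With $\sigma_p:=|a_1(\lambda_1)|^2\to0$, formulas \eqref{rank.one} and \eqref{hierarchy} give
\[
S_p=\mathrm{Id}-i\bar\omega\sigma_p\,e_1e_1^*+o(\sigma_p).
\]
For $x\in\R$, the powers $S_p^{\lfloor x/\sigma_p\rfloor}$ thus converge to $\exp(-i\bar\omega x\,e_1e_1^*)$. Hence $ie_1e_1^*\in\mathfrak g$. By conjugation, also $ivv^*\in\mathfrak g$ for $v=S_pe_1$. After discarding finitely many $p$, none of these vectors $v$ is orthogonal to $e_1$.

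Together with $e_1$, they span the first factor $\C^N$. Indeed, let $c\in\C^N$ be orthogonal to $e_1$ and to all $S_pe_1$. By \eqref{rank.one}, $\sum_{l\geq2}c_la_l(1+o(1))=0$. If $c\neq0$, then by \eqref{hierarchy} the first non-zero term of this sum dominates the others, which is impossible.

\medskip

\emph{Step 3. Conclusion.} For a subspace $Y$, let $\mathfrak u(Y)$ be the space of anti-Hermitian operators which vanish on $Y^\perp$. We claim that if $\mathfrak u(Y)\subset\mathfrak g$, $ivv^*\in\mathfrak g$, and $v$ is not orthogonal to $Y$, then $\mathfrak u(Y+\C v)\subset\mathfrak g$.

Write $v=y+z$, with $0\neq y\in Y$ and $z\perp Y$. If $P_Y$ is the orthogonal projection onto $Y$, then $[iP_Y,ivv^*]=zy^*-yz^*\in\mathfrak g$. Conjugating by the unitary group of $Y$ and taking real multiples, we get $z\tilde y^*-\tilde yz^*\in\mathfrak g$ for all $\tilde y\in Y$. Subtracting from $ivv^*$ one such element and $iyy^*$, we get $izz^*\in\mathfrak g$. This proves the claim.

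Starting from $Y=\C e_1$, the claim and Step 2 show that $\Gamma$ contains the first factor $\UN$. The projection of $\Gamma$ onto the other $r-1$ factors is the closed group associated with $\lambda_2,\dots,\lambda_r$. By induction on $r$, it is all of $\UN^{r-1}$. Therefore $\Gamma=\UN^r$.
\end{proof}

\end{document}
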